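\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\KK}{\mathbf K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\TO}{\mathrm{Top}/\mathrm{O}}
\newcommand{\FO}{\mathrm{F}/\mathrm{O}}
\newcommand{\FT}{\mathrm{F}/\mathrm{Top}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

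\title[Smooth structures on covers of locally symmetric spaces]
{Many smooth structures on finite covers of locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed locally symmetric space of noncompact type and
dimension at least $5$ has finite covers with arbitrarily many pairwise
nondiffeomorphic smooth structures. No condition on the compact dual is
needed. We also decide whether Okun's condition on the dual can be omitted
from his theorem on connected sums with exotic spheres. It can be omitted
for arithmetic complex hyperbolic manifolds of simple type, but not in
general: in dimension $40$ there are a locally symmetric space and an exotic
sphere such that the connected sum changes none of the finite covers.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed locally symmetric space of noncompact type and dimension
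$n$. The aim of this paper is to prove that, as soon as $n\ge5$, suitable
finite covers of $X$ carry arbitrarily many pairwise nondiffeomorphic smooth
structures (Theorem~\ref{main}). In particular, every irreducible $X$ of
higher rank and dimension at least $5$ has a finite cover with as many
smoothings as we like that admit no metric of nonpositive curvature.

Most earlier examples are connected sums $X'\#\Sigma$, where $X'$ is a finite
cover of $X$ and $\Sigma$ belongs to the group $\Theta_n$ of homotopy spheres.
They go back to Farrell and Jones \cite{FJ1,FJ3}. The general result is due to
Okun \cite[Theorem 3.6]{O2}: for $n\ge7$, and with a restriction on
$2$-dimensional factors, $X'\#\Sigma_1$ and $X'\#\Sigma_2$ are not
diffeomorphic for a suitable $X'$, provided that the compact dual $X_u$
distinguishes $\Sigma_1$ from $\pm\Sigma_2$ up to concordance. This condition
always holds for real hyperbolic spaces and for complex groups, when
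$\Sigma_1\neq\pm\Sigma_2$. In the other rank one cases it has been checked for
particular spheres in particular dimensions \cite{FJ3,AF1,AF2,Ka}, most
recently in new infinite families by Basu and Biswas \cite{BB}. The method
gives at most $|\Theta_n|$ structures, so it gives no exotic ones when, for
example, $n=5,6$ or $12$.

It is natural to ask whether the condition on $X_u$ can simply be deleted from
Okun's theorem. We show that it cannot: for a certain lattice in $\SU(5,4)$
and a certain exotic sphere $\Sigma$, the manifold $X'\#\Sigma$ is
diffeomorphic to $X'$ for \emph{every} finite cover $X'$
(Theorem~\ref{counter}). On the other hand, it can be deleted for arithmetic
complex hyperbolic manifolds of simple type (Theorem~\ref{ball}). This yields
negatively curved exotic complex hyperbolic manifolds from all
even-dimensional exotic spheres.

The main theorem therefore uses smoothings other than connected sums.
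Section~\ref{S2} explains how to obtain smoothings from cohomology classes.
In Section~\ref{S3} we construct covers in which these classes fall into many
orbits under the automorphisms of the fundamental group. The main step turns
Borel regulator classes into torsion classes of many different orders.
Section~\ref{S4} contains the main theorem, and Section~\ref{S5} the two
results on connected sums.

Several of the ideas have a history. The passage from concordance to
diffeomorphism follows \cite{FJ1,O2}. Classes in $H^3(X;\F_2)$ were used by
Ontaneda \cite{On} to change the structure of certain hyperbolic
$6$-manifolds. Lemma~\ref{character} refines the usual proof of the Lubotzky
alternative \cite{LS}. Elements of algebraic $K$-theory were attached to
locally symmetric spaces in \cite{Go,Ku}, and the idea of recovering regulator
classes from their reductions modulo primes appears in \cite{CV,Ve}. For
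hyperbolic $3$-manifolds, Proposition~\ref{torsion} also follows from a theorem
of Sun \cite{Su}.

\section{Cohomology classes and smooth structures}\label{S2}

The statements of this section apply to arbitrary manifolds.

Let $M$ be a closed smooth manifold of dimension $n\ge5$. Concordance classes
of smooth structures on $M$ correspond to elements of $[M,\TO]$, naturally with
respect to diffeomorphisms, and concordant structures are diffeomorphic
\cite{KS}. The space $\TO$ is an infinite loop space \cite{BV}. Its homotopy
groups are $\pi_3=\Z/2$, the finite groups $\pi_j=\Theta_j$ for $j\ge7$, and
zero otherwise. It is the fibre of $\FO\to\FT$, where $\mathrm F$ is the monoid
of stable self-equivalences of spheres. The odd homotopy groups of $\FT$
vanish, and its localization at $2$ is the product of the spaces
$K(\Z_{(2)},4i)$ and $K(\Z/2,4i-2)$, $i\ge1$; see \cite{MM}.

Brumfiel, Madsen and Milgram proved that the pullback of the Kervaire class to
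$\FO$ is concentrated in the degrees $2^j-2$. We use this in the following form.

\begin{Theorem}[\cite{BMM}]\label{BMM}
If $4i$ is not a power of $2$, there is a class in $H^{4i-2}(\FT;\F_2)$ which
is nonzero on $\pi_{4i-2}(\FT)$ and pulls back to zero on $\FO$.
\end{Theorem}

\begin{Lemma}\label{detect}
Let $d\le n$, and suppose that one of the following holds:
\begin{enumerate}
\item[(i)] $d=3$;
\item[(ii)] $d\equiv3\pmod4$, $d\ge7$ and $n\le2d$;
\item[(iii)] $d\equiv1\pmod8$ and $d\ge9$.
\end{enumerate}
Then there are a prime $p$ and a map
$$e\colon[M,\TO]\to H^d(M;\F_p),$$
natural for $n$-dimensional complexes $M$, whose image contains the reduction
of every class in $H^d(M;\Z)$. In case {\rm(i)} we have $p=2$, and there is
$k_0=k_0(n)$ such that the image also contains the reduction of every class in
$H^3(M;\Z/2^k)$ for $k\ge k_0$.
\end{Lemma}

\begin{proof}
The $n$-th Postnikov section of $\TO$ is the product of its primary parts. Let
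$P$ be the $p$-primary part, so that $[M,\TO]\to[M,P]$ is onto. For the first
assertion it suffices to find maps
$$K(\Z,d)\xrightarrow{\ s\ }P\xrightarrow{\ e\ }K(\Z/p,d)$$
whose composite is onto on $\pi_d$.

(i) Take $p=2$, and let $e$ be the first Postnikov section. Since
$\pi_3(\FO)=0$, the map $\Omega(\FT)\to\TO$ is onto on $\pi_3$. Its restriction
to the looped factor $K(\Z_{(2)},4)$ gives $s$.

By Serre's computation, $H^*(K(\Z/2^k,3);\F_2)$ is a polynomial algebra whose
generators are those of $H^*(K(\Z,3);\F_2)$ together with Steenrod operations on
the $k$-th Bockstein of the fundamental class. This Bockstein pulls back to
zero on $K(\Z/2^{k+1},3)$. Hence
$$\varinjlim_k H^*(K(\Z/2^k,3);\F_2)\cong H^*(K(\Z,3);\F_2).$$
By the five lemma the same is true for any cohomology theory with finitely
many nonzero coefficient groups, all of them finite $2$-groups. In particular
$s$ factors through some $K(\Z/2^{k_0},3)$, which proves the last assertion.

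(ii) Write $d=4k-1$. By the Bang--Zsigmondy theorem there is an odd prime $p$
modulo which $2$ has order $2k-1$. Then $p\equiv1\pmod{4k-2}$, so $p\ge d$.
Moreover $p$ divides $|\Theta_d|$, because $2^{2k-1}-1$ divides $|bP_{4k}|$
\cite{KM}. The homotopy groups of $P$ lie in degrees from $7$ to $n$. Between
$p$-local Eilenberg--Mac Lane spectra there are no nonzero maps of degree $j$
with $2\le j<2p-2$, and $n-6<2p-2$. By induction the $k$-invariants of the
infinite loop space $P$ vanish. Thus $P$ has a factor $K(\Z/p^a,d)$ with
$a\ge1$, which provides $s$ and $e$.

(iii) Take $p=2$. Theorem~\ref{BMM} gives a map
$\kappa\colon\FT\to K(\Z/2,d+1)$ which is nullhomotopic on $\FO$. A
nullhomotopy defines a map $\TO\to K(\Z/2,d)$ whose composite with
$\Omega(\FT)\to\TO$ is $\Omega\kappa$. It factors through $P$, and this is $e$.
The looped factor $K(\Z/2,d+1)$ of $\FT$ gives $s$.
\end{proof}

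We turn to connected sums. Let $M$ be connected and oriented, and let
$c\colon M\to S^n$ have degree one. The structure $M\#\Sigma$ corresponds to
$c^*\Sigma\in[M,\TO]$. The kernel of $c^*\colon\Theta_n\to[M,\TO]$ is the
\emph{concordance inertia group} $I_c(M)$. Let $\alpha_1$ be an element of
order $3$ in the stable stem $\pi_3^s$.

\begin{Lemma}\label{inertia}
\begin{enumerate}
\item[(a)] If $TM$ is stably fibre homotopically trivial, then $I_c(M)=0$.
\item[(b)] If $\langle p_1(M),z\rangle\not\equiv0\pmod3$ for some
$z\in H_4(M;\Z)$, then $y\circ\alpha_1\in I_c(M)$ for every
$y\in\pi_{n-3}(\TO)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $\TO=\Omega^\infty\mathbf E$. Let $T$ be the Thom spectrum of the stable
normal bundle of $M$, with Thom class $U$ in degree $0$, and let
$\iota\colon S^0\to T$ be the inclusion of a fibre. By Atiyah duality
\cite{At}, $c^*$ is identified with
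$$(1\wedge\iota)_*\colon\pi_n(\mathbf E)\to\pi_n(\mathbf E\wedge T).$$
In case (a) the map $\iota$ has a left inverse, so $c^*$ is injective.

For (b) it suffices to show that $\iota\alpha_1=0$, and we may localize at $3$.
The cofibre $C$ of $\iota$ is $0$-connected, and the first nonzero positive
stable stem is now $\pi_3^s=\Z/3$. So the Hurewicz map
$\pi_4(C)\to H_4(C)\cong H_4(M)$ is onto. Choose $S^4\to C$ representing $z$,
and let $\partial\in\pi_3^s$ be its boundary. Then $\iota$ extends to a map
$S^0\cup_\partial e^4\to T$ carrying the $4$-cell to the class of $z$; in
particular $\iota\partial=0$. By Wu's formula $\mathcal P^1U=\pm p_1(M)U$, the
operation $\mathcal P^1$ is nonzero in this two-cell complex. Hence
$\partial=\pm\alpha_1$.
\end{proof}

\section{Cohomology of finite covers}\label{S3}

In this section $X=\Gamma\backslash G/K$ is \emph{irreducible}. By this we mean
that $G$ is a connected semisimple Lie group with trivial centre and no compact
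factors, $K$ is a maximal compact subgroup, and $\Gamma$ is a torsion-free
irreducible cocompact lattice. We give $X$ the metric defined by the Killing
form. We write $\fg=\mathfrak k\oplus\fp$ for the Cartan decomposition and put
$$\delta(X)=\rank\fg_\C-\rank\mathfrak k_\C.$$
The lattice need not be arithmetic. Covers are connected unless we say
otherwise.

We begin with classes of degree one. Since $\Gamma$ is a finitely generated
linear group in characteristic $0$ which is not virtually solvable, the strong
approximation theorem applies to it \cite[Window 9]{LS}. It provides a subgroup
$\Gamma_0$ of finite index, a nontrivial simply connected semisimple $\Q$-group
$\mathbf S\subset\GL_r$ and a homomorphism
$\sigma\colon\Gamma_0\to\mathbf S(\Q)$ with the following property: each
subgroup of finite index in $\Gamma_0$ maps onto $\mathbf S(\F_\ell)$ for all
but finitely many primes $\ell$.

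\begin{Lemma}\label{character}
Let $\Lambda\le\Gamma_0$ have finite index, let $\Phi\subset\Lambda$ be finite,
and let $p^m$ be a prime power. There are a subgroup $\Lambda'\le\Lambda$ of
finite index and an epimorphism $x\colon\Lambda'\to\Z/p^m$ such that each
element of $\Phi$ has a $\Lambda$-conjugate in $\Lambda'$, and $x$ vanishes on
all such conjugates.
\end{Lemma}

\begin{proof}
Choose a number field $E$ over which $\mathbf S$ has a split maximal torus
$\mathbf T$ and a Borel subgroup $\mathbf B\supset\mathbf T$, and over which
each $\sigma(\phi)$, $\phi\in\Phi$, lies in some Borel subgroup. Enlarge $E$ so
that it contains all $p^m$-th roots of $1$ and of the eigenvalues of the
$\sigma(\phi)$. Let $\ell$ be a large prime which splits completely in $E$, and
reduce modulo a prime of $E$ above $\ell$. Let $\Lambda'$ be the preimage of
$\mathbf B(\F_\ell)$. The Borel subgroups over $\F_\ell$ are conjugate under
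$\mathbf S(\F_\ell)$, onto which $\Lambda$ maps. So each $\phi$ has a conjugate
in $\Lambda'$.

The weights of the faithful representation $\mathbf S\subset\GL_r$ generate the
character group of $\mathbf T$, so some weight $\chi$ is not divisible by $p$.
Then
$$x\colon\Lambda'\to\mathbf B(\F_\ell)\xrightarrow{\ \chi\ }
\F_\ell^\times/(\F_\ell^\times)^{p^m}\cong\Z/p^m$$
is onto. The value of $\chi$ on a conjugate of $\phi$ is an eigenvalue of
$\sigma(\phi)$ modulo $\ell$, and hence a $p^m$-th power.
\end{proof}

For a closed nonpositively curved manifold $W$ and $L\ge0$, let
$U_L(W)\subset H^1(W;\F_p)$ consist of the homomorphisms $\pi_1W\to\F_p$ that
vanish on all elements of translation length at most $L$. These subspaces
decrease with $L$ and are invariant under isometries.

\begin{Corollary}\label{lengths}
For every prime $p$ and every $N$ there are a finite cover $Y$ of $X$ and
numbers $L_0<\dots<L_N$ with
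$U_{L_0}(Y)\supsetneq\dots\supsetneq U_{L_N}(Y)$.
\end{Corollary}

\begin{proof}
Put $\Lambda_0=\Gamma_0$ and $L_0=0$. Given $\Lambda_k$ and $L_k$, apply
Lemma~\ref{character} with $m=1$ to representatives of the finitely many
conjugacy classes of $\Lambda_k$ of length at most $L_k$. We obtain
$\Lambda_{k+1}$ and $x_{k+1}$. Let $L_{k+1}$ be the length of an element on
which $x_{k+1}$ is nonzero; necessarily $L_{k+1}>L_k$.

Let $i\le k$. If $\Lambda_k$ has an element of length $L_i$ on which $x_i$ is
nonzero, then so does $\Lambda_{k+1}$, namely a conjugate of that element.
Therefore, on the cover $Y$ defined by $\Lambda_N$, the class $x_i$ lies in
$U_{L_{i-1}}(Y)$ but not in $U_{L_i}(Y)$.
\end{proof}

When $\delta(X)>0$ we can also control classes of higher degree. Let $\Z_2$ and
$\Q_2$ denote the $2$-adic integers and numbers, and let $v$ be the $2$-adic
valuation.

\begin{Definition}
A class $\xi\in H^{2i-1}(X;\Z_2)$ is \emph{diagonalizable} if there is a
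constant $c$ with the following property. For every $M$ there is a finite,
possibly disconnected, covering $\pi\colon Y\to X$ with $v(\deg\pi)\le c$ and
$$\pi^*\xi=\sum_a x_a\,y_a^{\,i-1}\quad\text{in }H^{2i-1}(Y;\Z/2^M),$$
where $x_a\in H^1(Y;\Z/2^M)$ and the $y_a$ are torsion classes in $H^2(Y;\Z)$.
\end{Definition}

Such classes come from algebraic $K$-theory. Let $E\subset\C$ be a number field
containing $\sqrt{-1}$, let $R=\mathcal O_E[1/m]$ with $m$ even, and let
$d=2i-1\ge3$. The group $K_d(R)$ is finitely generated. \'Etale $K$-theory
provides homomorphisms
$$\ch\colon K_d(R')\to H^1_{\text{\'et}}(R',\Z_2(i)),$$
where $R'$ is $R$ or one of its residue fields. They commute with reduction,
and for $R'=R$ they identify $K_d(R)\otimes\Q_2$ with
$H^1_{\text{\'et}}(R,\Z_2(i))\otimes\Q$; see \cite{DF} and \cite[VI.8]{We}.

Let $\KK(R)$ be the connective $K$-theory spectrum. A representation
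$\rho\colon\Gamma\to\GL_r(R)$ defines a map $\Sigma^\infty X_+\to\KK(R)$, also
denoted by $\rho$. Direct sums of representations correspond to sums of maps.
Put
$$V_d(\rho)=\rho^*H^d(\KK(R);\Q)\subset H^d(X;\Q).$$

\begin{Lemma}\label{diagonal}
The space $V_d(\rho)\otimes\Q_2$ is spanned by diagonalizable classes.
\end{Lemma}

\begin{proof}
The positive stable stems are finite, so obstruction theory gives a map of
nonzero degree from $H\Z$ to the $d$-th Postnikov section of the sphere
spectrum. Smashing with it, we get a homomorphism
$\theta\colon H_d(\mathbf A)\to\pi_d(\mathbf A)$, natural for connective
spectra $\mathbf A$. It is a rational isomorphism.

Let $\Pi$ be the \'etale fundamental group of $R$, and $\Pi_0$ the kernel of the
$2$-adic cyclotomic character. The restriction map
$H^1(\Pi,\Z_2(i))\to\Hom(\Pi_0,\Z_2)$ has kernel $H^1(\Pi/\Pi_0,\Z_2(i))$. This
is a torsion group, because $\Pi/\Pi_0$ is abelian and acts nontrivially on
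$\Z_2(i)$. For $g\in\Pi_0$ let $\phi_g\colon K_d(R)\to\Z_2$ be $\ch$ followed by
evaluation at $g$. It follows that the $\phi_g$ span $\Hom(K_d(R),\Q_2)$. Hence
the homomorphisms
$$\phi_g\,\theta\,\rho_*\colon H_d(X)\to\Z_2$$
span $V_d(\rho)\otimes\Q_2$. Fix $g$, let $\xi'\in H^d(X;\Z_2)$ induce this
homomorphism, and let $t$ be the order of the torsion subgroup of $H_{d-1}(X)$.
We show that $\xi=t\xi'$ is diagonalizable.

Let $M\ge2$. Represent the images under $\ch$ of finitely many generators of
$K_d(R)$ by cocycles. Modulo $2^M$, these cocycles and the cyclotomic character
factor through a finite quotient of $\Pi$. By Chebotarev's theorem, some prime
of $R$ has a Frobenius element with the same image as $g$ in this quotient. Let
$\F_q$ be its residue field. Then $q\equiv1\pmod{2^M}$. Since $\ch$ commutes
with reduction, $\phi_g$ modulo $2^M$ factors as
$$K_d(R)\to K_d(\F_q)\xrightarrow{\ \phi\ }\Z/2^M,$$
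where $\phi$ is $\ch$ followed by evaluation at Frobenius. Choose
$u\in H^d(\KK(\F_q);\Z/2^M)$ inducing $\phi\theta$ on integral homology, and let
$\bar\rho\colon\Gamma\to\GL_r(\F_q)$ be the reduction of $\rho$. The classes
$\bar\rho^*u$ and $\xi'$ induce the same homomorphism $H_d(X)\to\Z/2^M$. By the
universal coefficient theorem,
$$\xi=\bar\rho^*(tu)\quad\text{in }H^d(X;\Z/2^M).$$

Let $Y\to X$ be the covering defined by the action of $\Gamma$ on the complete
flags in $\F_q^r$. Its degree is $\prod_{j\le r}(q^j-1)/(q-1)$, which has
valuation $v(r!)$ because $q\equiv1\pmod4$. Over $Y$ the structure group of
$\bar\rho$ reduces to the upper triangular group. With coefficients in
$\Z/2^M$, this group has the same cohomology as its diagonal subgroup, on which
the standard representation is a sum of characters $\chi_1,\dots,\chi_r$. So
the pullback of $tu$ to $Y$ is $\sum_a\chi_a^*u_1$, where
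$u_1\in H^d(\F_q^\times;\Z/2^M)$ is the restriction of $tu$ to $\GL_1(\F_q)$.
By periodicity of the cohomology of a cyclic group, $u_1=xy^{i-1}$, where $x$
has degree one and $y$ generates the finite group $H^2(\F_q^\times;\Z)$. Take
$x_a=\chi_a^*x$ and $y_a=\chi_a^*y$.
\end{proof}

\begin{Lemma}\label{regulator}
Suppose that $\delta(X)>0$. After replacing $X$ by a finite cover, there are
representations $\rho,\rho'$ as above for which one of the following holds:
\begin{enumerate}
\item[(a)] $V_d(\rho)\ne0$ for some $d\ge5$;
\item[(b)] $V_3(\rho)\cdot V_3(\rho')\ne0$;
\item[(c)] $V_3(\rho)\cdot H^2(X;\Q)\ne0$;
\item[(d)] $\dim X=3$ and $V_3(\rho)\ne0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Selberg's lemma we may assume that $\Gamma$ lifts to the simply connected
algebraic group $\mathbf G$ with Lie algebra $\fg$. As $X$ is not a surface,
Weil's local rigidity theorem gives $H^1(\Gamma;\fg)=0$. Consequently $\Gamma$
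is conjugate in $\mathbf G(\C)$ to a group of algebraic points
\cite[Chapters VI, VII]{Ra}. So every algebraic representation $\rho$ of
$\mathbf G(\C)$ restricts, up to conjugacy, to a representation
$\Gamma\to\GL_r(R)$ for some $R$ as above.

The Borel class $b_d\in H^d(\GL(\C);\R)$ is primitive, so it comes from
$H^d(\KK(\C);\R)$. Thus $\rho^*b_d\in V_d(\rho)\otimes\R$. Up to a nonzero
constant, $\rho^*b_d$ is represented by the parallel form on $X$ given by the
restriction to $\fp$ of
$$P_{\rho,d}(A_1,\dots,A_d)=\sum_{\pi\in S_d}\operatorname{sgn}(\pi)
\tr\bigl(\rho(A_{\pi(1)})\cdots\rho(A_{\pi(d)})\bigr);$$
see \cite{Bu}. A nonzero parallel form is harmonic, so its cohomology class is
nonzero.

Let $G_u\subset\mathbf G(\C)$ be the compact form with Lie algebra
$\mathfrak k\oplus\sqrt{-1}\,\fp$, and let $\tau$ be the Cartan involution. We
claim that $P=P_{\rho,d}$ is nonzero on $\fp$ if $\tau^*P\ne P$. Regard $P$ as
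a bi-invariant form on $G_u$, and pull it back by the map
$G_u/G_u^\tau\to G_u$ induced by $g\mapsto g\tau(g)^{-1}$. The result is an
invariant form, equal to the restriction of $2^dP$ at the base point. Since the
class $[P]$ is primitive, the further pullback of this form to $G_u$ represents
$[P]-[\tau^*P]\ne0$. This proves the claim.

The polynomials $\tr\rho(A)^i$ span the invariant polynomials of degree $i$ on
$\fg_\C$, and they transgress to multiples of $P_{\rho,2i-1}$. So the forms
$P_{\rho,d}$ span the primitive classes of $G_u$. Hence (a) holds whenever
$\tau$ moves a primitive class of degree at least $5$.

Since $\delta(X)>0$, the involution $\tau$ is outer on the complexification of
some simple factor of $\fg$. If this factor is absolutely simple, then $\tau$
acts nontrivially on its primitive classes. It fixes the one in degree $3$,
which comes from the Killing form, so (a) holds. If the factor is a complex Lie
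algebra, then $\tau$ interchanges the two summands of its complexification, and
(a) holds unless the factor is $\mathfrak{sl}_2(\C)$.

In the remaining case all simple factors of $\fg$ are $\mathfrak{sl}_2(\C)$ or
$\mathfrak{sl}_2(\R)$, because a group with an irreducible lattice is isotypic
\cite[\S5.6]{Mor}. For the standard representation $\rho$ of a factor
$\mathfrak{sl}_2(\C)$, the class $\rho^*b_3$ is a nonzero multiple of the volume
form of the corresponding hyperbolic $3$-space. If there is no other factor, we
have (d). Otherwise its product with the volume form of a second factor is a
nonzero parallel form, and we have (b) or (c).
\end{proof}

\begin{Proposition}\label{torsion}
Suppose that $\delta(X)>0$. Put $j=2$ if $\dim X=3$, and $j=4$ otherwise. For
every $N$ there is a finite cover $Y$ of $X$ such that $H^j(Y;\Z)$ has a direct
summand $\Z/2^s$ for at least $N$ different values of $s\ge1$.
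\end{Proposition}

\begin{proof}
Pass to the cover of Lemma~\ref{regulator}. By Lemma~\ref{diagonal} there is a
class $\eta\in H^*(X;\Z_2)$ of infinite order which, in the four cases, has the
form $\xi$, $\xi\xi'$, $\xi\omega$ or $\xi$. Here $\xi$ and $\xi'$ are
diagonalizable and $\omega\in H^2(X;\Z)$. Hence there is a constant $c$ such
that for every $M$ we have a possibly disconnected covering $Y_M\to X$, whose
degree has valuation at most $c$, on which
\begin{equation}\label{eq}
\eta=\sum_a w_a h_a\quad\text{in }H^*(Y_M;\Z/2^M)
\end{equation}
for some classes $h_a$ and some \emph{torsion} classes $w_a\in H^j(Y_M;\Z)$.
Indeed, in the four cases the $w_a$ have the form $y^2$, $yy'$, $y\omega$ or
$y$; in case (b) we use the fibre product of the coverings for $\xi$ and
$\xi'$. Replace the $w_a$ by their $2$-primary components, and choose $m(M)$
such that $2^{m(M)}$ annihilates all of them.

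Fix $z\in H_*(X;\Z)$ with $\langle\eta,z\rangle\ne0$, and put
$C=v(\langle\eta,z\rangle)+Nc$. Choose $M_1,\dots,M_N$ with
$$M_1>C,\qquad M_{k+1}>m(M_k)+2C.$$
The degree of the fibre product of $Y_{M_1},\dots,Y_{M_N}$ over $X$ has
valuation at most $Nc$. So the same is true for one of its components, say $Y$.
The value of $\eta$ on the transfer of $z$ to $Y$ has valuation at most $C$.

Let $M$ be one of the $M_k$. The order of $\eta$ in $H^*(Y;\Z/2^M)$ is at least
$2^{M-C}$. By \eqref{eq}, the same holds for the reduction of the pullback
$w\in H^j(Y;\Z)$ of some $w_a$. Decompose $H^j(Y;\Z)$ into indecomposable cyclic
groups. Then $w$ has a component, of valuation $\nu$ in a summand $\Z/2^s$, with
$$\min(s,M)-\nu\ge M-C.$$
This gives $s\ge M-C$ and $\nu\le C$. Since $2^{m(M)}w=0$, we also have
$s-\nu\le m(M)$. Therefore
$$M-C\le s\le m(M)+C.$$
By the choice of the $M_k$, the $N$ values of $s$ obtained in this way are
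positive and strictly increasing.
\end{proof}

\section{Exotic smoothings of finite covers}\label{S4}

We now combine the two preceding sections. Call a locally symmetric space
\emph{split} if it is a Riemannian product of irreducible ones, in the sense of
Section~\ref{S3}. Split spaces are orientable, and every closed locally
symmetric space of noncompact type has a split finite cover, up to rescaling
the metric on the factors \cite[5.22]{Ra}.

Two rigidity theorems are needed to pass from concordance to diffeomorphism.

\begin{Theorem}[Mostow \cite{Mo}]
Let $X_1$ and $X_2$ be irreducible and of dimension greater than $2$. Every
isomorphism $\pi_1X_1\to\pi_1X_2$ is induced by an isometry.
\end{Theorem}

\begin{Theorem}[Farrell--Jones \cite{FJ2}]\label{FJ}
Let $M$ be a closed nonpositively curved manifold of dimension at least $5$. A
self-homotopy equivalence of $M\times[0,1]$ which restricts to a homeomorphism
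of the boundary is homotopic, relative to the boundary, to a homeomorphism.
\end{Theorem}

The group $\Out(\pi_1X)$ is the group of homotopy classes of self-homotopy
equivalences of $X$. So it acts on $[X,\TO]$ and on the cohomology of $X$.

\begin{Lemma}[cf.\ \cite{FJ1}, {\cite[Lemma 3.5]{O2}}]\label{rigid}
Let $X=W\times Z$ be split and of dimension at least $5$, where $Z$ is the
product of those irreducible factors which are surfaces.
\begin{enumerate}
\item[(a)] Every element of $\Out(\pi_1X)$ is represented by the product of an
isometry of $W$ and a diffeomorphism of $Z$.
\item[(b)] Two smooth structures on $X$ are diffeomorphic if and only if their
classes in $[X,\TO]$ lie in one orbit of $\Out(\pi_1X)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) By the Borel density theorem, the fundamental groups of the irreducible
factors are centreless and directly indecomposable. A decomposition of a
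centreless group into such factors is unique. So an automorphism of $\pi_1X$
permutes the factors, and it preserves their dimensions. Now apply Mostow's
theorem to the factors of $W$, and the Dehn--Nielsen--Baer theorem to those
of $Z$.

(b) By (a), structures in the same orbit are diffeomorphic. Conversely, let
$f\colon X_\alpha\to X_\beta$ be a diffeomorphism between two smoothings of $X$.
By (a), $f$ is homotopic to a diffeomorphism $g$ of the standard structure. Then
$g^{-1}f\colon X_\alpha\to X_{g^*\beta}$ is a diffeomorphism which is homotopic
to the identity of $X$. Theorem~\ref{FJ} gives a homeomorphism of
$X\times[0,1]$ equal to the identity at one end and to $g^{-1}f$ at the other.
The pullback of $X_{g^*\beta}\times[0,1]$ by this homeomorphism is a concordance
between $g^*\beta$ and $\alpha$.
\end{proof}

We can now prove the main theorem.

\begin{Theorem}\label{main}
Let $X$ be a closed locally symmetric space of noncompact type and dimension
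$n\ge5$. For every $N$ there is a finite cover of $X$ which has at least $N$
pairwise nondiffeomorphic smooth structures.
\end{Theorem}

\begin{proof}
We may assume that $X$ is split. The maps $e$ of Lemma~\ref{detect} are natural.
So by Lemma~\ref{rigid} it suffices to find a split cover $X'$ for which the
image of one of them contains at least $N$ orbits of $\Out(\pi_1X')$. This is
certainly so if the image contains a strictly monotone chain of $N$ invariant
subspaces. We distinguish four cases.

\smallskip
\emph{Case 1: some irreducible factor $X_1$ has $\delta(X_1)>0$.} Write
$X=X_1\times X_2$, where $X_2$ may be a point. We use Lemma~\ref{detect}(i).

Suppose first that $\dim X_1>3$. Take the cover $Y$ of $X_1$ given by
Proposition~\ref{torsion} for the number $N+k_0$, and put $X'=Y\times X_2$. Then
$H^4(X';\Z)$ has a summand $\Z/2^s$ for at least $N$ values $s\ge k_0$. Let
$$F_k=\operatorname{im}\bigl(H^3(X';\Z/2^k)\to H^3(X';\F_2)\bigr).$$
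These subspaces are invariant and decreasing, and $F_s\ne F_{s+1}$ exactly when
$H^4(X';\Z)$ has a summand $\Z/2^s$. For $k\ge k_0$ they lie in the image of
$e$. This gives the required chain.

Suppose next that $\dim X_1=3$, so that $X_2$ is not a point. By
Proposition~\ref{torsion} there is a cover $Y$ of $X_1$ such that $H_1(Y)$ has
summands $\Z/2^s$ for $N$ values of $s$. Let $m$ exceed all these values.
Applying Lemma~\ref{character} to one factor of $X_2$, we get a split cover
$Y_2$ of $X_2$ such that $H_1(Y_2)$ maps onto $\Z/2^m$. Put $X'=Y\times Y_2$. By
the K\"unneth formula $H_2(X')$, and hence $H^3(X';\Z)$, has summands $\Z/2^s$
for the same $N$ values. Let $F'_k$ be the reduction modulo $2$ of the subgroup
of $H^3(X';\Z)$ annihilated by $2^k$. These subspaces are invariant and
increasing, they lie in the image of $e$, and $F'_{s-1}\ne F'_s$ for each of our
values of $s$.

\smallskip
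\emph{Case 2: $X$ is a product of $r$ surfaces.} Here $r\ge3$. Choose $X'$ so
that all factors have the same large genus $g$. Let $A\subset H^3(X';\F_2)$ be
the span of the products of three classes of degree one. Then
$\dim A\ge(2g)^3$. The integral cohomology of $X'$ is torsion-free, so $A$ lies
in the image of the map of Lemma~\ref{detect}(i).

For $u\in A$ let $l(u)$ be the least number of such products with sum $u$. The
function $l$ is invariant. At most $2^{6grt}$ classes have $l\le t$, so the
maximum of $l$ is at least $4g^2/(3r)$. Removing a term from a shortest
expression lowers $l$ by exactly one, so all smaller values occur too. For large
$g$ there are therefore at least $N$ orbits.

\smallskip
In the two remaining cases all factors have $\delta=0$. Thus all of them have
even dimension and nonzero Euler characteristic. We write $X=W\times Z$ as in
Lemma~\ref{rigid}, and we may assume that $W$ is not a point.

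\smallskip
\emph{Case 3: $n\not\equiv6\pmod8$.} The degree $d=n-1$ satisfies (ii) or (iii)
of Lemma~\ref{detect}. Let $p$ be the corresponding prime. For any split cover
$X'$ the group $H^n(X';\Z)$ is torsion-free, so $e$ maps onto
$H^{n-1}(X';\F_p)$.

Replace one irreducible factor of $W$ by the cover $Y$ of
Corollary~\ref{lengths}. Call the result $W'$, and put $X'=W'\times Z$. A class
pulled back from $Y$ lies in $U_L(W')$ exactly when it lies in $U_L(Y)$. So the
subspaces
$$U_{L_i}(W')\subset H^1(W';\F_p)\subset H^1(X';\F_p)$$
form a strictly decreasing chain. They are invariant by Lemma~\ref{rigid}(a). By
Poincar\'e duality, their annihilators in $H^{n-1}(X';\F_p)$ form the required
chain.

\smallskip
\emph{Case 4: $n\equiv6\pmod8$.} The degree $d=n/2$ satisfies (i) or (ii) of
Lemma~\ref{detect}. So for any cover $X'$ the image of $e$ has at least
$p^{\,\dim H^d(X';\Q)}$ elements.

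Choose a tower of split regular covers $W_k\to W$, of degrees $D_k$, whose
fundamental groups have trivial intersection. Put $X'_k=W_k\times Z$. The middle
$L^2$-Betti number of $W$ is $|\chi(W)|>0$. By L\"uck's approximation theorem,
the middle Betti number of $W_k$ is asymptotic to $|\chi(W)|D_k$
\cite[Chapters 5, 13]{Lu}. The middle Betti number of $Z$ is nonzero. Hence the
size of the image of $e$ for $X'_k$ grows exponentially with $D_k$.

On the other hand, the Kazhdan--Margulis lower bound for covolumes of lattices
\cite[Chapter XI]{Ra} gives $|\Isom(W_k)|=O(D_k)$. By Lemma~\ref{rigid}(a),
$\Out(\pi_1X'_k)$ acts on $H^*(W_k;\F_p)\otimes H^*(Z;\F_p)$ through a subgroup
of $\Isom(W_k)\times\GL(H^*(Z;\F_p))$, which has order $O(D_k)$. So the number
of orbits tends to infinity.
\end{proof}

\begin{Corollary}
Let $X$ be irreducible, of rank at least $2$ and dimension at least $5$. For
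every $N$, some finite cover of $X$ has $N$ pairwise nondiffeomorphic smooth
structures, none of which admits a metric of nonpositive sectional curvature.
\end{Corollary}

\begin{proof}
By the rigidity theorem of Eberlein and Gromov \cite{Eb,BGS}, a closed
nonpositively curved manifold homotopy equivalent to a finite cover $X'$ of $X$
is isometric to $X'$ up to rescaling the factors. So only the standard
diffeomorphism type admits such a metric, and Theorem~\ref{main} applies.
\end{proof}

\section{Connected sums with exotic spheres}\label{S5}

Let $X$ be split, oriented and of dimension at least $5$. A self-homotopy
equivalence of $X$ acts on the image of $\Theta_n$ in $[X,\TO]$ through its
degree. By Lemma~\ref{rigid}, if $X\#\Sigma_1$ and $X\#\Sigma_2$ are
diffeomorphic, then $\Sigma_1-\Sigma_2$ or $\Sigma_1+\Sigma_2$ lies in $I_c(X)$.
Okun's tangential map gives a finite cover $X'$ with $I_c(X')\subset I_c(X_u)$
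\cite{O1,O2}. This cover may be taken split, so his restriction on
$2$-dimensional factors is not needed. The question whether his condition on
$X_u$ is needed is then the question whether $I_c(X')=0$ for some finite cover
$X'$.

For complex hyperbolic manifolds we use the following theorem of Stover and
Toledo, found independently by Hill. An arithmetic lattice in
$\mathrm{PU}(m,1)$ is of \emph{simple type} if it is defined by a hermitian form
over a number field. Cocompact lattices of this type exist for all $m$.

\begin{Theorem}[{\cite[Theorem 1.1]{ST}}]\label{ST}
The preimage of a cocompact arithmetic lattice of simple type in any connected
cover of $\mathrm{PU}(m,1)$ is residually finite.
\end{Theorem}

\begin{Theorem}\label{ball}
Let $X$ be a closed arithmetic complex hyperbolic manifold of simple type and
complex dimension $m\ge4$, and let $\epsilon>0$. There is a finite cover $X'$ of
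$X$ with $I_c(X')=0$. Thus $X'\#\Sigma_1$ and $X'\#\Sigma_2$ are not
diffeomorphic unless $\Sigma_1=\pm\Sigma_2$ in $\Theta_{2m}$. The cover can be
chosen so that every $X'\#\Sigma$ has a metric with sectional curvatures in
$[-4-\epsilon,-1+\epsilon]$.
\end{Theorem}

\begin{proof}
Let $H$ be the Hopf bundle over $\C P^m$, let $j$ be the order of the finite
group $\tilde J(\C P^m)$ \cite{At}, and put $D=j\cdot m!$. The element
$$H^D-1=\sum_{k=1}^m\binom Dk(H-1)^k$$
is divisible by $j$ in $\tilde K(\C P^m)$. So $H^D$ is stably fibre
homotopically trivial.

Passing to a finite cover, we may assume that $\pi_1X$ lifts to $\SU(m,1)$. Let
$V$ be the resulting flat bundle of rank $m+1$, and let $L\subset V$ be the
tautological line bundle. Then $TX\oplus\C\cong L^*\otimes V$. A flat complex
vector bundle over a finite complex becomes trivial on a finite cover \cite{DS},
so we may assume that $TX\oplus\C\cong(m+1)L^*$.

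Up to sign, $c_1(L)$ modulo $D$ is the class of the central extension of
$\pi_1X$ induced by the connected $D$-fold cover of $\SU(m,1)$. By
Theorem~\ref{ST} this extension has a subgroup of finite index which meets
$\Z/D$ trivially. So $c_1(L)$ is divisible by $D$ on some finite cover $X'$.
Since $\dim X'=2m$, it follows that $L^*\cong f^*H^D$ for some
$f\colon X'\to\C P^m$. Hence the tangent bundles of $X'$ and of all its finite
covers are stably fibre homotopically trivial, and Lemma~\ref{inertia}(a)
applies to them.

Finally, Farrell and Jones \cite{FJ3} construct a metric with the stated
curvature bounds on $X'\#\Sigma$, for any homotopy sphere $\Sigma$, once the
injectivity radius of $X'$ is large enough. Since $\Theta_{2m}$ is finite and
$\pi_1X$ is residually finite, a further cover achieves this for all $\Sigma$.
\end{proof}

The group $I_c(\C P^m)$ is nonzero for many $m$ \cite{BK}. So
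Theorem~\ref{ball} detects spheres that the compact dual does not.

In higher rank, central extensions behave in the opposite way. The next theorem
is Deligne's \cite{De}, combined with the computation of the metaplectic kernel
by Prasad and Rapinchuk \cite{PR1}; see \cite[\S3.1]{St} for this formulation.

\begin{Theorem}\label{Deligne}
Let $\mathbf H$ be an absolutely almost simple, simply connected group over a
totally real field $k$, of real rank at least $2$ and with central congruence
kernel. The preimage of an arithmetic subgroup in a connected cover of
$\mathbf H(k\otimes\R)$ of degree greater than $2$ is not residually finite.
\end{Theorem}

By results of Rapinchuk and Tomanov, the congruence kernel is central if
$\mathbf H$ is the special unitary group of a hermitian form in at least $4$
variables over a quadratic extension of $k$, and $\mathbf H(k\otimes\R)$ has
real rank at least $2$; see \cite[\S5]{PR2}.

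Let $k=\Q(\sqrt2)$ and $E=k(\sqrt{-1})$, and consider the hermitian forms
$$h_0=\langle1,1,-\sqrt2,-\sqrt2\rangle,\qquad
h=h_0\oplus h_0\oplus\langle1\rangle$$
over $E$. They have signatures $(2,2)$ and $(5,4)$ at one real place of $k$, and
are definite at the other. A torsion-free subgroup $\Gamma$ of finite index in
$\SU(h,\mathcal O_E)$ is therefore a cocompact lattice in $\SU(5,4)$. It defines
a closed locally symmetric space $X$ of dimension $40$.

\begin{Theorem}\label{counter}
For this $X$ there is an exotic sphere $\Sigma\in\Theta_{40}$ such that
$X'\#\Sigma$ is diffeomorphic to $X'$ for every finite cover $X'$ of $X$.
\end{Theorem}

\begin{proof}
We first construct $\Sigma$. In the $3$-primary stable stems we have
$\beta_1=\pm\langle\alpha_1,\alpha_1,\alpha_1\rangle\in\pi_{10}^s$,
$\alpha_1\beta_1^3=0$ and $\beta_1^4\ne0$ \cite{To,Rav}. So an element
$\varepsilon\in\langle\alpha_1,\alpha_1,\beta_1^3\rangle\subset\pi_{37}^s$
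satisfies $\alpha_1\varepsilon=\pm\beta_1^4\ne0$. Regard $\varepsilon$ as an
element of $\pi_{37}(\mathrm F)$. Since $\pi_{37}(\FT)=0$, its image in
$\pi_{37}(\FO)$ lifts to some $y\in\pi_{37}(\TO)$. Put
$$\Sigma=y\circ\alpha_1\in\Theta_{40}.$$
The image of $\Sigma$ in $\pi_{40}(\FO)$ is that of $\pm\beta_1^4$, which is
nonzero because $\pi_{40}(\mathrm O)=\Z/2$. Thus $\Sigma$ is exotic. By
Lemma~\ref{inertia}(b) it remains to find, in each $X'$, an integral $4$-cycle
on which $p_1$ is not divisible by $3$.

The symmetric space of $\SU(5,4)$ is the space of negative definite $4$-planes
in $\C^9$. Let $Q$ be the tautological bundle over $X'$, so that
$TX'=Q^*\otimes Q^\perp$. Put $a=c_1(Q)$ and $b=\ch_2(Q)$. The bundle
$Q\oplus Q^\perp$ is flat, so in rational cohomology
$$\ch(TX')=(4-a+b+\cdots)(5-a-b+\cdots),\qquad
p_1(X')=2\ch_2(TX')=2(a^2+b).$$

Choose a torsion-free arithmetic subgroup $\Delta$ of $\SU(h_0)$ with
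$\Delta\times\Delta\subset\pi_1X'$. Let $Y$ be the corresponding locally
symmetric space of $\SU(2,2)$, and $Q_0$ its tautological $2$-plane bundle. We
claim that $\langle c_1(Q_0),z\rangle\not\equiv0\pmod3$ for some
$z\in H_2(Y;\Z)$. Otherwise $c_1(Q_0)$ is the sum of a multiple of $3$ and a
torsion class. A torsion class in $H^2(Y;\Z)$ is the Bockstein of a character of
finite order, so it vanishes on a finite cover. On that cover $c_1(Q_0)$ is zero
modulo $3$. But up to sign this is the class of the extension of $\Delta$
induced by the connected threefold cover of $\SU(2,2)$. The extension would then
split over a subgroup of finite index and be residually finite, contrary to
Theorem~\ref{Deligne}.

The direct sum of negative planes defines a map $f\colon Y\times Y\to X'$, and
$f^*Q$ is the sum of the pullbacks of $Q_0$ from the two factors. A class of
degree $4$ pulled back from one factor vanishes on $z\times z$. So only the
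cross term of $a^2$ contributes, and
$$\langle p_1(X'),f_*(z\times z)\rangle=4\langle c_1(Q_0),z\rangle^2
\not\equiv0\pmod3.\qedhere$$
\end{proof}

Theorem~\ref{main} fails in dimensions at most $3$, where smooth structures are
unique, and our methods say nothing about dimension $4$. They also do not show
that $X$ itself, rather than a finite cover, has an exotic structure. In rank
one we do not claim that the structures of Theorem~\ref{main} carry negatively
curved metrics, as those of \cite{AF1,AF2,BB} and of Theorem~\ref{ball} do.
Finally, we do not know whether a closed quaternionic hyperbolic manifold always
has a finite cover with $I_c=0$.

\begin{thebibliography}{BMM}

\bibitem[AF1]{AF1} C.\,S. Aravinda, F.\,T. Farrell, \emph{Exotic negatively
curved structures on Cayley hyperbolic manifolds}, J. Differential Geom. 63
(2003).

\bibitem[AF2]{AF2} C.\,S. Aravinda, F.\,T. Farrell, \emph{Exotic structures and
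quaternionic hyperbolic manifolds}, in: Algebraic groups and arithmetic, Tata
Inst. Fund. Res. (2004).

\bibitem[At]{At} M.\,F. Atiyah, \emph{Thom complexes}, Proc. London Math. Soc.
11 (1961).

\bibitem[BGS]{BGS} W. Ballmann, M. Gromov, V. Schroeder, \emph{Manifolds of
nonpositive curvature}, Birkh\"auser (1985).

\bibitem[BB]{BB} S. Basu, A. Biswas, \emph{Exotic structures on hyperbolic
manifolds via the EO-theory of projective spaces}, arXiv:2610.10070.

\bibitem[BK]{BK} S. Basu, R. Kasilingam, \emph{Inertia groups of
high-dimensional complex projective spaces}, Algebr. Geom. Topol. 18 (2018).

\bibitem[BV]{BV} J.\,M. Boardman, R.\,M. Vogt, \emph{Homotopy invariant
algebraic structures on topological spaces}, Lecture Notes in Math. 347 (1973).

\bibitem[BMM]{BMM} G. Brumfiel, I. Madsen, R.\,J. Milgram, \emph{PL
characteristic classes and cobordism}, Ann. of Math. 97 (1973).

\bibitem[Bu]{Bu} J.\,I. Burgos Gil, \emph{The regulators of Beilinson and
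Borel}, CRM Monograph Series 15 (2002).

\bibitem[CV]{CV} F. Calegari, A. Venkatesh, \emph{A torsion Jacquet--Langlands
correspondence}, Ast\'erisque 409 (2019).

\bibitem[De]{De} P. Deligne, \emph{Extensions centrales non r\'esiduellement
finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris 287 (1978).

\bibitem[DS]{DS} P. Deligne, D. Sullivan, \emph{Fibr\'es vectoriels complexes
\`a groupe structural discret}, C. R. Acad. Sci. Paris 281 (1975).

\bibitem[DF]{DF} W.\,G. Dwyer, E.\,M. Friedlander, \emph{Algebraic and etale
$K$-theory}, Trans. Amer. Math. Soc. 292 (1985).

\bibitem[Eb]{Eb} P. Eberlein, \emph{Rigidity of lattices of nonpositive
curvature}, Ergodic Theory Dynam. Systems 3 (1983).

\bibitem[FJ1]{FJ1} F.\,T. Farrell, L.\,E. Jones, \emph{Negatively curved
manifolds with exotic smooth structures}, J. Amer. Math. Soc. 2 (1989).

\bibitem[FJ2]{FJ2} F.\,T. Farrell, L.\,E. Jones, \emph{Topological rigidity for
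compact nonpositively curved manifolds}, Proc. Sympos. Pure Math. 54, Part 3
(1993).

\bibitem[FJ3]{FJ3} F.\,T. Farrell, L.\,E. Jones, \emph{Complex hyperbolic
manifolds and exotic smooth structures}, Invent. Math. 117 (1994).

\bibitem[Go]{Go} A. Goncharov, \emph{Volumes of hyperbolic manifolds and mixed
Tate motives}, J. Amer. Math. Soc. 12 (1999).

\bibitem[Ka]{Ka} R. Kasilingam, \emph{Farrell--Jones spheres and inertia groups
of complex projective spaces}, arXiv:1510.03029.

\bibitem[KM]{KM} M. Kervaire, J. Milnor, \emph{Groups of homotopy spheres I},
Ann. of Math. 77 (1963).

\bibitem[KS]{KS} R. Kirby, L. Siebenmann, \emph{Foundational essays on
topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies
88 (1977).

\bibitem[Ku]{Ku} T. Kuessner, \emph{Locally symmetric spaces and $K$-theory of
number fields}, arXiv:0904.0919.

\bibitem[LS]{LS} A. Lubotzky, D. Segal, \emph{Subgroup growth}, Birkh\"auser
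(2003).

\bibitem[L\"u]{Lu} W. L\"uck, \emph{$L^2$-invariants: theory and applications to
geometry and $K$-theory}, Springer (2002).

\bibitem[MM]{MM} I. Madsen, R.\,J. Milgram, \emph{The classifying spaces for
surgery and cobordism of manifolds}, Ann. of Math. Studies 92 (1979).

\bibitem[Mor]{Mor} D.\,W. Morris, \emph{Introduction to arithmetic groups},
Deductive Press (2015).

\bibitem[Mos]{Mo} G.\,D. Mostow, \emph{Strong rigidity of locally symmetric
spaces}, Ann. of Math. Studies 78 (1973).

\bibitem[O1]{O1} B. Okun, \emph{Nonzero degree tangential maps between dual
symmetric spaces}, Algebr. Geom. Topol. 1 (2001).

\bibitem[O2]{O2} B. Okun, \emph{Exotic smooth structures on nonpositively curved
symmetric spaces}, Algebr. Geom. Topol. 2 (2002) 381--389.

\bibitem[On]{On} P. Ontaneda, \emph{Hyperbolic manifolds with negatively curved
exotic triangulations in dimension six}, J. Differential Geom. 40 (1994).

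\bibitem[PR1]{PR1} G. Prasad, A.\,S. Rapinchuk, \emph{Computation of the
metaplectic kernel}, Publ. Math. IH\'ES 84 (1996).

\bibitem[PR2]{PR2} G. Prasad, A.\,S. Rapinchuk, \emph{Developments on the
congruence subgroup problem after the work of Milnor, Bass and Serre}, in:
Collected papers of John Milnor V, Amer. Math. Soc. (2010).

\bibitem[Rag]{Ra} M.\,S. Raghunathan, \emph{Discrete subgroups of Lie groups},
Springer (1972).

\bibitem[Rav]{Rav} D.\,C. Ravenel, \emph{Complex cobordism and stable homotopy
groups of spheres}, Academic Press (1986).

\bibitem[St]{St} M. Stover, \emph{Residual finiteness and discrete subgroups of
Lie groups}, arXiv:2407.07680.

\bibitem[ST]{ST} M. Stover, D. Toledo, \emph{Residual finiteness for central
extensions of lattices in $\mathrm{PU}(n,1)$ and negatively curved projective
varieties}, arXiv:2108.12404.

\bibitem[Su]{Su} H. Sun, \emph{Virtual homological torsion of closed hyperbolic
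$3$-manifolds}, J. Differential Geom. 100 (2015).

\bibitem[To]{To} H. Toda, \emph{An important relation in homotopy groups of
spheres}, Proc. Japan Acad. 43 (1967).

\bibitem[Ve]{Ve} A. Venkatesh, \emph{Derived Hecke algebra and cohomology of
arithmetic groups}, Forum Math. Pi 7 (2019).

\bibitem[We]{We} C. Weibel, \emph{The $K$-book}, Graduate Studies in Math. 145
(2013).

\end{thebibliography}

\end{document}
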